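\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\msf}{\mathsf}
\newcommand{\eps}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\push}{push}
\DeclareMathOperator{\pop}{pop}
\DeclareMathOperator{\supp}{supp}

\title[Failure of the Arrhenius Law]
{Failure of the Arrhenius Law for Small-Noise Diffusions with Smooth Drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

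\begin{document}

\begin{abstract}
Consider the diffusion $\dd X^\eps_t=b(X^\eps_t)\dd t+\sqrt{2\eps}\dd B_t$ on a flat torus, with $b$ smooth. Freidlin--Wentzell theory gives the exponential order of its transition times and of its invariant measure when the flow has finitely many equivalence classes. We show that smoothness cannot replace this finiteness assumption. We construct a $C^\infty$ drift for which $\eps\log\bb E\tau$, with $\tau$ the exit time from a smooth domain, has no limit. Its invariant measure switches between two disjoint regions, with exponentially large odds, infinitely often as $\eps\to0$. Hence there is no large deviation principle for the invariant measure and no full $\Gamma$-expansion of the level-two rate functional. The equivalence classes of this drift contain a nontrivial continuum, which answers negatively Mather's question on the quotient Aubry set of $C^\infty$ Lagrangians. In the other direction, the invariant measures satisfy a large deviation principle whenever the space of classes has zero length, and in particular for every smooth drift in dimension at most three.
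\end{abstract}

\maketitle

\section{Introduction}

Metastable transitions of a diffusion with noise of variance $\eps$ are expected to take times of order $e^{\Delta/\eps}$, where the barrier $\Delta$ does not depend on $\eps$. This is the Arrhenius law. The finer descriptions of metastability all rest on it: the barriers order the time scales, and prefactors and effective Markov chains are then computed at each scale. We ask whether the barriers exist for every smooth drift.

We study
\begin{equation}\label{eq:sde}
 \dd X^\eps_t=b(X^\eps_t)\dd t+\sqrt{2\eps}\dd B_t
\end{equation}
on a flat torus $\mc X$, with $b\in C^\infty$ and $B$ a standard Brownian motion. Let $\pi_\eps$ be the invariant probability measure. Our main result, Theorem~\ref{thm:main}, provides a drift, a starting point $x$ and a set $\mc E$ with smooth boundary whose hitting time satisfies
\begin{equation}\label{eq:intro}
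 \liminf_{\eps\to0}\eps\log\bb E^\eps_x\tau_{\mc E}
 <\limsup_{\eps\to0}\eps\log\bb E^\eps_x\tau_{\mc E}.
\end{equation}
Moreover, $\pi_\eps(\mc E)$ is exponentially close to $0$ along one sequence of temperatures and exponentially close to $1$ along another.

Freidlin and Wentzell \cite[Chapter~6]{FW} identify the exponents under the hypothesis that all limit sets of the flow lie in finitely many compact equivalence classes. Work on sharp asymptotics without a Gibbs measure, such as \cite{BR,LMN}, stays within this hypothesis. So do the full $\Gamma$-expansions of the level-two rate functional obtained by Landim, Lee and Mariani \cite{LLM} and by Landim and Maura \cite{LM}. Kim and Seo \cite{KS} derive such an expansion from a complete metastable hierarchy, and single out the construction of the hierarchy, when $\pi_\eps$ is not explicit, as the outstanding problem. Our results show that for general smooth drifts this problem has an obstruction already at the exponential order, and they locate the obstruction.

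There are three contributions.

\emph{First, we disprove the Arrhenius law and the large deviation principle for $\pi_\eps$ in the class of smooth drifts.} The noise is additive and elliptic, and the state space is compact. For gradient drifts $\pi_\eps$ is explicit and always satisfies a large deviation principle, so the effect is a nonreversible one.

\emph{Second, we show that the equivalence classes of a smooth drift can form a continuum.} These classes are the points of the quotient Aubry set of the Lagrangian $\frac14|v-b(x)|^2$. Mather proved that this quotient is totally disconnected in low dimensions \cite{Ma03}. He gave counterexamples of finite differentiability \cite{Ma04}, related to Whitney's function \cite{Wh}, and asked whether total disconnectedness holds for all $C^\infty$ Lagrangians; see \cite[Section~1]{FFR}. To our knowledge the question has remained open. Theorem~\ref{thm:mather} gives a negative answer.

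\emph{Third, we remove the finiteness hypothesis whenever the space of classes has zero length.} Theorem~\ref{thm:positive} proves the large deviation principle for $\pi_\eps$ in that case. By a theorem of Fathi, Figalli and Rifford \cite{FFR}, this covers every smooth drift in dimension at most three.

The counterexample runs a counter in base $N$, whose digits are carried by the disks of an infinite Tower of Hanoi. Digit $j$ is read every $2^j$ steps and never lies deeper than $j$ in a stack. Corrupting it therefore costs an action of order at least $64^{-j}$, which is much more than its weight $N^{-j}$. A tower with $k$ disks adds $N^{1-k}$ to the counter in each cycle, provided that it passes a test on the noise amplified by a factor of order $N^{k/2}$. The test is easy to pass only if $\eps N^k$ lies in a certain window. As $\eps\to0$, the sequence $(\eps N^k)_k$ alternately meets and misses this window, and this produces \eqref{eq:intro}.

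Encoding stacks by piecewise affine maps is due to Moore \cite{Mo}. Machines that behave hierarchically from every configuration go back to Hooper \cite{Ho}; see also \cite{COT}. Related ideas appear in the real-time counters of Seiferas and Vit\'anyi \cite{SV} and in the fault-tolerant automata of G\'acs \cite{Ga}. Chazottes and Hochman \cite{CH} used embedded computation to make lattice Gibbs measures diverge at zero temperature. No result from these papers is needed below.

Sections~\ref{sec:model} and~\ref{sec:results} give the setting and the results. Sections~\ref{sec:counter} and~\ref{sec:drift} construct the counter and the drift. Sections~\ref{sec:slow} and~\ref{sec:fast} treat the two sequences of temperatures. Section~\ref{sec:mather} exhibits the continuum of classes, and Section~\ref{sec:positive} proves the large deviation principle.

\section{Model and equivalence classes}\label{sec:model}

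A flat torus is a product of circles of arbitrary lengths. Write $\bb P^\eps_x$ and $\bb E^\eps_x$ for the law and expectation of \eqref{eq:sde} started at $x$, and $\tau_A$ for the hitting time of a closed set $A$. Set
\[
 V_T(x,y)=\inf\Big\{\frac14\int_0^T|\dot\gamma-b(\gamma)|^2\dd t:\ \gamma(0)=x,\ \gamma(T)=y\Big\},
 \qquad V=\inf_{T>0}V_T .
\]
The integral is the \emph{action} of $\gamma$. On bounded time intervals the paths of \eqref{eq:sde} satisfy a large deviation principle with speed $1/\eps$ and this rate, uniformly in the starting point \cite{FW}. The functions $V_T$ and $V$ are Lipschitz. The \emph{Aubry set}
\[
 \mc A=\{x:\liminf_{T\to\infty}V_T(x,x)=0\}
\]
is compact and contains every $\omega$-limit set of the flow of $b$. It carries the pseudometric
\[
 \mathfrak d(x,y)=V(x,y)+V(y,x).
\]
Identifying points at distance zero gives a compact metric space $\mc Q$, the \emph{space of classes}. It is the quotient Aubry set of the Tonelli Lagrangian $\frac14|v-b(x)|^2$; see \cite{FFR}.

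We use the following consequence of Khasminskii's cycle formula \cite[Chapter~6]{FW}. If $A$ and $A'$ are disjoint closed sets with finite mean hitting times, then
\begin{equation}\label{eq:cycle}
 \pi_\eps(A')\le\frac{\sup_{x\in A'}\bb E^\eps_x\tau_A}{\inf_{x\in A}\bb E^\eps_x\tau_{A'}} .
\end{equation}
Indeed, the process can be in $A'$ only between an arrival in $A'$ and the next arrival in $A$.

\section{Main results}\label{sec:results}

\begin{theorem}[Oscillating exponents]\label{thm:main}
There exist a flat torus, a drift $b\in C^\infty$, a closed set $\mc E$ with smooth boundary, a closed set $\mc T$ in the interior of $\mc E$, a nonempty open set $\mc O$ disjoint from $\mc E$, a constant $\Delta>0$, and two geometric sequences $\eps_k^-,\eps_k^+\to0$ with the following properties for all large $k$.
\begin{enumerate}
\item For $\eps=\eps_k^-$,
\[
 \inf_{x\in\mc O}\bb E^\eps_x\tau_{\mc E}\ge e^{3\Delta/\eps},\qquad \pi_\eps(\mc E)\le e^{-\Delta/\eps}.
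\]
\item For $\eps=\eps_k^+$,
\[
 \sup_{x\in\mc X}\bb E^\eps_x\tau_{\mc E}\le e^{2\Delta/\eps},\qquad \pi_\eps(\mc T)\ge1-e^{-\Delta/\eps}.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}
For this drift, $(\pi_\eps)$ satisfies no large deviation principle with speed $1/\eps$. The level-two rate functionals $\mc I_\eps$ admit no full $\Gamma$-expansion in the sense of \cite[Definition~3.2]{KS}.
\end{corollary}

\begin{proof}
A rate function would vanish somewhere on $\mc T$ by (2), and would be at least $\Delta$ on the interior of $\mc E$ by (1). In a full $\Gamma$-expansion, the last functional is a $\Gamma$-limit of multiples of $\mc I_\eps$ and has a single zero. Since $\mc I_\eps(\pi_\eps)=0$, this would force $\pi_\eps$ to converge weakly, contrary to (1) and (2).
\end{proof}

\begin{theorem}[A continuum of classes]\label{thm:mather}
For the drift of Theorem~\ref{thm:main}, the space $\mc Q$ has a connected component with more than one point.
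\end{theorem}

\begin{theorem}[Large deviations without finiteness]\label{thm:positive}
Let $b$ be a smooth drift on a flat torus. If $\mc Q$ has zero one-dimensional Hausdorff measure, then $(\pi_\eps)$ satisfies a large deviation principle with speed $1/\eps$. This holds for every smooth $b$ when $\dim\mc X\le3$.
\end{theorem}

\begin{remark}
The dimension in Theorem~\ref{thm:main} is large, and the drift is not real analytic. We do not know the smallest possible dimension, nor whether analytic examples exist. The drift also violates the standing assumption of \cite{KS} that the recurrent dynamics consists of finitely many hyperbolic equilibria. Our results say nothing about hierarchies in that narrower class.
\end{remark}

Theorem~\ref{thm:main} follows from estimates for a two-parameter family of drifts.

\begin{proposition}\label{prop:family}
There are constants $\theta,C>0$ and geometric sequences $\eps_k^\pm\to0$ such that the following holds. For every integer $L\ge4$ and every $D>0$ there is a smooth drift on a flat torus with a coordinate $s\in\bb R/(2L+8)\bb Z$ for which, when $\eps$ is small:
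\begin{enumerate}
\item if $\eps=\eps_k^-$, then $\inf_{|s|\le1}\bb E^\eps\tau_{\{|s|\ge L\}}\ge e^{(4\theta L-C)/\eps}$;
\item if $\eps=\eps_k^+$, then $\sup\bb E^\eps\tau_{\{|s|=L+4\}}\le e^{(\theta L+C)/\eps}$;
\item $\sup\bb E^\eps\tau_{\{|s|\le1\}}\le e^{(D+C)/\eps}$ and $\inf_{|s|=L+4}\bb E^\eps\tau_{\{|s|\le L+3\}}\ge e^{(D-C)/\eps}$.
\end{enumerate}
The suprema and infima are over starting points, and $|s|\in[0,L+4]$ is the distance to $0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $L$ so that $\Delta=\theta L\ge4C$, and put $D=5\Delta/2$. Let $\mc E=\{|s|\ge L\}$, $\mc T=\{|s|\ge L+3\}$ and $\mc O=\{|s|<1\}$. The bounds on hitting times follow from items (1) and (2) of the proposition. For $\eps=\eps^-_k$, apply \eqref{eq:cycle} with $A=\{|s|\le1\}$ and $A'=\mc E$. For $\eps=\eps_k^+$, apply it with $A=\{|s|=L+4\}$ and $A'=\{|s|\le L+3\}$. In both cases the ratio is at most $e^{-(3\Delta/2-2C)/\eps}\le e^{-\Delta/\eps}$.
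\end{proof}

\section{A self-organizing counter}\label{sec:counter}

\subsection{Stacks and instructions}

Fix an integer $N\ge2^{10}$. A \emph{label} is a quadruple
\[
 (\msf l,\msf t,\msf c,\msf d)\in\{0,1\}\times\{0,1\}\times\{-1,0,1\}\times\{0,\dots,N-1\}.
\]
Its entries are the last-disk flag, the toggle, the carry and the digit. There are also three \emph{calls}: $+1$, $-1$ and $\mathrm{idle}$. Choose $\nu$ with $2^\nu\ge12N+3$, and give the labels and calls distinct centres $\kappa_\alpha\in\{-\frac12,\frac12\}^\nu$. Put
\[
 Q=[-1,1]^\nu,\qquad \push_\alpha(u)=\kappa_\alpha+u/4,\qquad \pop_\alpha=\push_\alpha^{-1},\qquad Q_\alpha=\push_\alpha(Q).
\]
A point of the \emph{cell} $Q_\alpha$ represents a stack with $\alpha$ on top. We use the maximum norm on stacks. Distinct cells are at distance at least $\frac12$, and every $\push_\alpha$ maps $\frac23Q$ into itself.

A \emph{state} is $x=(x^0,x^1,x^2,x^\Pi)\in(\bb R^\nu)^4$. The first three stacks are the \emph{pegs}, indexed by $\bb Z/3\bb Z$, and $\Pi$ is the \emph{call stack}. Each step has a \emph{spare} peg $e$, which it leaves unchanged. A \emph{move} with sign $\sigma=\pm1$ pops a label $(\msf l,\msf t,\msf c,\msf d)$ from peg $e+\sigma$ and pushes a new label on peg $e-\sigma$, as follows.
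\begin{enumerate}
\item[(M1)] If $\msf l=1$, the label is unchanged, and $\mathrm{idle}$ is pushed on $\Pi$.
\item[(M2)] If $\msf l=0$ and $\msf t=0$, the new label is $(0,1,0,\msf d)$, and the call $-\sigma$ is pushed on $\Pi$.
\item[(M3)] If $\msf l=0$ and $\msf t=1$, the label on top of peg $e-\sigma$ is first read. Let $\msf c'$ be its carry, and write $\msf d+\msf c'=N\msf c''+\msf d''$ with $0\le\msf d''<N$. The new label is $(0,0,\msf c'',\msf d'')$.
\end{enumerate}
The \emph{output} of the move is the carry of the new label.

There are two kinds of step. A \emph{forced} step is a move with a prescribed sign. A \emph{called} step first pops a call from $\Pi$. If the call is $\pm1$, the step is then a move with that sign. If the call is $\mathrm{idle}$, the step is \emph{idle}: it multiplies $x^\Pi$ and the two non-spare pegs by $\frac12$.

An \emph{instruction} $a$ specifies the kind of step, its spare peg, and the symbols read. It determines an affine map $F_a$, which acts on each stack by a positive dilation and a translation. It is \emph{admissible} at $x$ if each symbol it reads is on top of the corresponding stack, and $x^\Pi$ and the two non-spare pegs lie in $Q$.

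\begin{definition}
A \emph{run} of sign $\sigma$ is a sequence $(x_n,a_n)$, indexed by an interval of integers, such that $a_n$ is admissible at $x_n$, the steps are alternately forced with sign $\sigma$ and called, and the spare pegs satisfy $e_{n+1}=e_n-\sigma$. Its \emph{errors} are $|x_{n+1}-F_{a_n}(x_n)|$. Its \emph{net output} is the sum of the outputs of its forced steps.
\end{definition}

We discard an initial called step, so that runs begin with a forced step. This does not change the net output.

\subsection{Reduction of runs}

The next lemma makes no assumption on the contents of the stacks.

\begin{lemma}\label{lem:reduce}
Consider a run of sign $\sigma$ whose errors are at most $\frac18$. Each forced step after the first pops the label pushed by the preceding forced step. Hence the flag $\msf l$ is the same in all forced steps.
\begin{enumerate}
\item If $\msf l=1$, every called step is idle. We then call the run \emph{terminal}.
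\item If $\msf l=0$, the called steps form a run of sign $-\sigma$, the \emph{reduced run}. Each of its errors is at most four times the sum of the two errors that it spans. The net outputs $O$ of the run and $\widetilde O$ of the reduced run satisfy $|O|\le2+|\widetilde O|/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let step $n$ be forced, with spare peg $e$. It pushes a label $\beta$ on peg $e-\sigma$, which is the spare peg of step $n+1$. Step $n+2$ has spare peg $e+\sigma$, so it pops from $e+2\sigma=e-\sigma$. At that time this peg is within $\frac14$ of $Q_\beta$ and lies in some cell. That cell is $Q_\beta$. In the same way, a call pushed at step $n$ is the call read at step $n+1$. This proves the first claim and (1).

If $\msf l=0$, the forced steps alternate between (M2) and (M3). At a called step $n$, define $\widetilde x_n$ from $x_n$ by popping from the spare peg the label pushed at step $n-1$. If step $n-1$ is of type (M2), also pop its call from $\Pi$, and regard step $n$ as forced with sign $-\sigma$. Otherwise regard it as called. The two kinds alternate, the resulting instructions $\widetilde a_n$ are admissible at $\widetilde x_n$, and $e_{n+2}=e_n+\sigma$.

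Step $n+1$ pops the label that was removed in $\widetilde x_n$, and everything it pushes is removed in $\widetilde x_{n+2}$. Thus $\widetilde x_{n+2}=F_{\widetilde a_n}(\widetilde x_n)$ in the absence of errors. The errors of steps $n$ and $n+1$ each pass through at most one uncancelled pop, which multiplies them by $4$.

Finally, let step $n$ be of type (M2), with spare peg $e$. Step $n+1$ has sign $-\sigma$ and spare peg $e-\sigma$, so it pushes a label on peg $e$. Step $n+2$ is of type (M3) and reads the top of peg $e$. Its incoming carry is therefore the output of step $n+1$. So the incoming carries are the outputs of the forced steps of the reduced run, up to one term at each end. Their sum is $NO$ plus the total change of the digit. Hence $N|O|\le|\widetilde O|+2+(N-1)$.
\end{proof}

Call the original run the \emph{level-$1$ run}, and its $(j-1)$-fold reduction, when defined, the \emph{level-$j$ run}. The steps of the latter are its \emph{slots}. They are $2^{j-1}$ original steps apart. The label moved in its forced slots is \emph{disk $j$}.

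\begin{lemma}\label{lem:gray}
Suppose the level-$j$ run is defined. Let $h(i)$ be the number of disks among $1,\dots,j-1$ whose toggle is $1$ after step $i$. If $n$ and $n+2^{j-1}$ are slots of level $j$, then
\[
 \sum_{n\le i<n+2^{j-1}}u^{h(i)}=(1+u)^{j-1},\qquad u>0 .
\]
Moreover, $h(n)=0$ if the slot $n$ is called, and $h(n)=1$ if it is forced and $j\ge2$.
\end{lemma}

\begin{proof}
Use induction on $j$. The interval between two slots of level $j+1$ consists of two such intervals of level $j$, separated by a move of disk $j$ that flips its toggle. A slot of level $j+1$ is a called slot of level $j$, and it is forced exactly when the toggle of disk $j$ is $1$.
\end{proof}

\subsection{Towers}

Let $k\in\{1,2,\dots,\infty\}$. Set $\beta_j=(0,0,0,\msf d_j)$ for $j<k$, and $\beta_k=(1,0,1,0)$ if $k$ is finite. The \emph{tower} with $k$ disks and digits $(\msf d_j)$ is the state in which $x^0=\push_{\beta_1}\circ\dots\circ\push_{\beta_k}(0)$ and the other stacks are $0$. For $k=\infty$ the composition is understood as a limit.

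\begin{lemma}\label{lem:tower}
Start from a tower at $n=1$, with sign $+1$ and spare pegs $e_n=-n$. The rules define an infinite run without errors. Step $n$ moves disk $j$ if $n$ is an odd multiple of $2^{j-1}$ and $j\le k$.

If $k<\infty$, step $n$ is idle when $2^k$ divides $n$, and all disks are then on the spare peg. Each stack is always the image of $0$ under at most $k$ pushes. If the digits are zero, the first $qN^{k-1}2^k$ steps have net output $q$, and no output is negative. If $k=\infty$, all outputs are zero.
\end{lemma}

\begin{proof}
For finite $k$ use induction, allowing either sign. The case $k=1$ is immediate. Given the run with $k-1$ disks and the opposite sign, insert a move of a new top disk before each of its steps. The computations in Lemma~\ref{lem:reduce} show that the result is a run. The last disk outputs $1$ every $2^k$ steps, and each other disk outputs $1$ once for every $N$ incoming carries. For $k=\infty$, any finite part of the run involves finitely many disks, and no carry is ever created.
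\end{proof}

\section{The drift}\label{sec:drift}

\subsection{Construction}

The parameters are chosen in the following order: absolute constants $c_1,c_2,c_0,R$; an integer $m\ge3$; the base $N$; a tolerance $\delta_0$; an amplitude $\varpi\ge1$; and finally $L$ and $D$. Constants $c,C$ never depend on $\eps$, $L$ or $D$. Until $\varpi$ is fixed in Section~\ref{sec:slow}, they do not depend on $\varpi$ either. Put
\[
 \rho=(N-1)^{-1/2},\qquad \rho_0=\frac1{20R},\qquad R'=\frac{100R^2}{\rho},\qquad \delta_j=\delta_08^{-j},\qquad v_j=\eps\varpi^2N^{j-1}.
\]

Step $n$ will have spare peg $-n$. It will be forced with sign $+1$ if $n$ is odd, and called otherwise. Let $\mathfrak I$ be the finite set of instructions for the six residues of $n$ modulo $6$. For $a\in\mathfrak I$, let $o_a$ be its output if $a$ is forced, and $0$ otherwise. Let $\rho_a$ be $1$, $\rho$ or $\rho^{-1}$ for moves of type (M1), (M2) or (M3) respectively, and $\rho_a=\rho_0$ for idle steps.

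The torus has five groups of coordinates:
\begin{itemize}
\item a phase $\vph\in\bb R/6\bb Z$;
\item the stacks $x\in(\bb R/8\bb Z)^{4\nu}$;
\item a sensor $y\in(\bb R/8R'\bb Z)^m$, for which $|y|$ is the Euclidean norm;
\item an instruction register $z\in(\bb R/10\bb Z)^{\mathfrak I}$;
\item a score $s\in\bb R/(2L+8)\bb Z$.
\end{itemize}
We choose the following smooth functions.
\begin{enumerate}
\item For $i=1,\dots,4$, a $1$-periodic function $\eta_i\ge0$ of mean one, supported modulo $1$ in the open interval $(\frac{i-1}4,\frac i4)$.
\item Functions $\chi_a(x,y)\in[0,1]$. On $\supp\chi_a$ we require that $x\in Q^4$, that $a$ is admissible at $x$, that $|y|\le2R$, and that $|y|\ge1$ if $a$ is idle. We require $\chi_a=1$ on the \emph{core}, where the same conditions hold with $\frac34Q$ in place of $Q$ (also in the definition of the cells), with $|y|\le R$, and with $|y|\ge2$ if $a$ is idle. We set $\chi_a=0$ unless $\lfloor\vph\rfloor$ is the residue of $a$. The product $\eta_1\chi_a$ is still smooth.
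\item Functions $\Psi_a(z),\Psi_a'(z)\in[0,1]$. In the maximum norm, $\Psi_a$ is $1$ within $0.3$ of the basis vector $\mathbf e_a$ and $0$ beyond $0.4$, while $\Psi'_a$ is $1$ within $0.1$ of $\mathbf e_a$ and $0$ beyond $0.2$.
\item Vector fields $Y_a(x)$ that agree on $(2Q)^4$ with the affine field whose time-one map is $F_a$. Its orbit from an admissible $x\in Q^4$ to $F_a(x)$ stays in $Q^4$.
\item A cutoff $\zeta(s)\in[0,1]$, equal to $1$ for $|s|\le L+2$ and $0$ for $|s|\ge L+3$.
\item An even potential $U(s)$ that vanishes for $|s|\le L+3$ and decreases strictly in $|s|$ to $U(L+4)=-D$.
\end{enumerate}
With $\Lambda_L=2\log(10(L+2))$, the drift is
\begin{equation}\label{eq:drift}
\begin{aligned}
 \dot\vph&=1,& \dot z_a&=10\,\eta_1(\vph)\,(\chi_a-z_a),\\
 \dot x&=\eta_2(\vph)\sum_a\Psi_a(z)Y_a(x),\qquad&
 \dot y&=\eta_2(\vph)\sum_a\Psi_a(z)(\log\rho_a)\,y,
\end{aligned}
\end{equation}
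\begin{equation}\label{eq:score}
 \dot s=\zeta(s)\Big[\eta_2(\vph)\sum_a\Psi_a(z)o_a-\Lambda_L\eta_3(\vph)\Big(1-\sum_a\Psi'_a(z)\Big)s-\eta_4(\vph)\sin2\pi s\Big]-U'(s).
\end{equation}
The fields for $z_a$ and $y$ are cut off smoothly outside $[-2,3]$ and $\{|y|\le R'\}$, respectively.

Thus each period has four quarters. The first reads an instruction into $z$. The second executes it. The third resets the score if the reading was not clean. The fourth draws the score towards an integer.

The coordinates $(\vph,x,z,s)$ receive the noise $\sqrt{2\eps}\dd B$. The sensor receives $\sqrt{2\eps}\,\varpi\dd B'$, with $B'$ independent of $B$. Replacing $y$ by $y/\varpi$ puts the system in the form \eqref{eq:sde}. Note that $(\vph,x,y,z)$ is an autonomous diffusion that does not involve $L$ or $D$.

\subsection{One step}

Lift $\vph$ to $\bb R$, and let $T_n$ be its hitting time of $n$. Step $n$ is the time interval $[T_n,T_{n+1}]$. Put
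\[
 \xi_n=\sqrt{2\eps}\sup_{T_n\le t\le T_{n+1}}|B_t-B_{T_n}|_\infty .
\]
These variables are independent and identically distributed functions of $B$. If $\xi_n>u$, the noise reaches size $u$ before time $T_n+1+u$. Hence
\begin{equation}\label{eq:tail}
 \bb P(\xi_n>u)\le C\exp\Big(-\frac{u^2}{4\eps(1+u)}\Big).
\end{equation}

Step $n$ is \emph{bad} if $\xi_n>\delta_1$. Take $\delta_0$ small. In a step that is not bad, only $\eta_i$ acts during the $i$th quarter, and $\int\eta_i(\vph_t)\dd t=1+O(\xi_n)$. Such a step is \emph{regular}, with instruction $a_n$, if $|z(T_n+\frac14)-\mathbf e_{a_n}|_\infty\le\frac14$. If there is no such instruction, it is a \emph{reset} step. Let $t_n$ be the first time in the first quarter at which some $\chi_a$ is positive, or $T_n+\frac14$ if there is none.

\begin{lemma}\label{lem:step}
The following statements hold if $\delta_0$ is small enough.
\begin{enumerate}
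\item If steps $n-1,\dots,n'$ are regular, then $(x,y)(t_i)\in\supp\chi_{a_i}$ for $n\le i\le n'$. The pairs $(x(t_i),a_i)$ form a run whose $i$th error is at most $C\max(\xi_i,\xi_{i+1})$.
\item Let $|s(T_n)|<L$, and put $S_n=\lceil s(T_n)-\frac14\rceil$. A regular step gives $S_{n+1}\le\max(S_n+o_{a_n},0)$, and a reset step gives $S_{n+1}\le0$. During either, $s\le\max(S_n,0)+2$. During a bad step, $s\le\max(S_n,0)+C(1+\xi_n)$ until $|s|$ reaches $L$. The symmetric statements hold for $-s$.
\item Suppose that step $n$ is not bad, that $|z(T_n)|_\infty\le\frac32$, and that $(x,y)$ stays in the core of $\chi_a$ during the first quarter. Then the step is regular with instruction $a$, and $x(T_{n+1})=F_a(x(T_n))+O(\xi_n)$. If $|s(T_n)|<L$, then $\lfloor s+\frac14\rfloor$ increases by at least $o_a$ over the step.
\end{enumerate}
\end{lemma}

\begin{proof}
After a regular step, $z$ lies in the region where its equation is linear. At the end of the next first quarter, $z_a$ is then within $10^{-2}$ of a weighted time average of $\chi_a$. So $z_{a_i}\ge\frac34$ forces $\chi_{a_i}>0$ at some time in that quarter. No other $\chi_a$ is positive in the quarter, because $x$ moves by at most $2\xi_i$ and distinct cells are $\frac12$ apart. In the second quarter $\Psi_{a_i}=1$ and the other $\Psi_a$ vanish. Gronwall's inequality now gives (1).

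For (2), the second quarter of a regular step adds $o_{a_n}+O(\xi_n)$ to $s$. The third quarter is a linear contraction towards $0$, and the noise changes its result by $O(\xi_n)$ uniformly in $\Lambda_L$. In a reset step all $\Psi'_a$ vanish, and this contraction brings $|s|$ below $\frac1{10}+O(\xi_n)$. The fourth quarter preserves order, up to $O(\xi_n)$, and moves each point of $\bb Z\pm\frac14$ a fixed distance towards the nearest integer. This absorbs the errors. In a bad step the duration is at most $1+\xi_n$, and the outward drift on $\{|s|\le L\}$ is bounded independently of $L$.

In (3), $z$ ends the first quarter within $10^{-2}$ of $\mathbf e_a$. Hence $\Psi_a=\Psi_a'=1$ for the rest of the step, and there is no contraction. The same estimates then apply.
\end{proof}

\subsection{The sensor}

A \emph{$j$-cycle} is the interval from a called slot $n$ of a level-$j$ run to the next called slot $n+2^j$. Fix a stopping time in the first quarter of step $n$, and let $y_0$ be the value of $y$ at that time. With integrals starting from that time, put
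\[
 \mu_t=\rho_0^{-1}\exp\int^t\eta_2(\vph)\sum_a\Psi_a(z)\log\rho_a\dd u,\qquad
 Z_t=\sqrt{2\eps}\,\varpi\int^t\mu_u^{-1}\dd B'_u .
\]
Until $|y|$ reaches $R'$ we have
\begin{equation}\label{eq:sensor}
 y_t=\mu_t(\rho_0y_0+Z_t).
\end{equation}
Conditionally on $B$ and on the past, $Z_t=\beta(A_t)$, where $\beta$ is an $m$-dimensional Brownian motion and $A_t=2\eps\varpi^2\int^t\mu_u^{-2}\dd u$.

\begin{lemma}\label{lem:sensor}
There are absolute constants $0<c_1<c_2$ with the following property, if $\delta_0$ is small enough. Suppose that steps $n,\dots,n+2^j-1$ are regular, that $\xi_i\le\delta_j$ throughout the cycle, and that the multipliers $\rho_{a_i}$ are those of a $j$-cycle of a terminal level-$j$ run. Then $\mu_t\le2/\rho_0$ throughout the cycle, and $\mu_t\le2$ from the end of step $n$ on. During the first quarter of step $n+2^j$,
\[
 \tfrac12\le\mu_t\le2,\qquad c_1v_j\le A_t\le c_2v_j .
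\]
The second half of the cycle alone contributes at least $c_1v_j$ to $A_t$.
\end{lemma}

\begin{proof}
Step $n$ is idle and multiplies $\mu$ by $\rho_0$. The move of disk $j$ leaves $\mu$ unchanged. Every other move multiplies it by $\rho$ or $\rho^{-1}$, according as it raises or lowers $h$. The accumulated error in $\log\mu$ is at most $C2^j\delta_j\le\log2$. Thus $\mu$ is within a factor $2$ of $\rho^{h(i)}$ from the end of the second quarter of step $i$ to the start of the second quarter of step $i+1$. It is monotone during second quarters. By Lemma~\ref{lem:gray}, the sum of $\rho^{-2h(i)}$ over each half of the cycle is $(1+\rho^{-2})^{j-1}=N^{j-1}$. Also $h=0$ at both ends of the cycle.
\end{proof}

We can now fix the first parameters:
\[
 c_0=\min\Big(\frac1{50c_2},\log2\Big),\qquad R=16\sqrt{c_2/c_1},\qquad v_*=\frac{36}{c_1m}.
\]
By the law of large numbers, $|\beta(v_*u)|^2\to36u/c_1$ in probability as $m\to\infty$, uniformly for $u\le c_2$. Choose $m$ so large that $3v_*\log2\le c_0/8$ and
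\begin{equation}\label{eq:pass}
 \bb P\Big(\inf_{c_1v_*\le u\le c_2v_*}|\beta(u)|\ge5,\ \ \sup_{u\le c_2v_*}|\beta(u)|\le7\sqrt{c_2/c_1}\Big)\ge\frac12 .
\end{equation}
Next choose $N\ge2^{10}$ so large that
\begin{align}
 \bb P\Big(\sup_{u\le c_2v}|\beta(u)|\ge\tfrac25\Big)&\le e^{-c_0/v}\qquad\text{for all }v\le N^{-1/2},\label{eq:cold}\\
 \sup_{w\in\bb R^m}\bb P\Big(\inf_{u\ge c_1N^{1/2}}|w+\beta(u)|\le4R\Big)&\le\frac14 .\label{eq:hot}
\end{align}
This is possible. Doob's inequality bounds the probability in \eqref{eq:cold} by $2^{m/2}e^{-1/(25c_2v)}$, and \eqref{eq:hot} follows from transience. Finally, define the two sequences of temperatures by
\[
 v_k=N^{1/2}\ \text{ when }\eps=\eps_k^-,\qquad v_k=v_*\ \text{ when }\eps=\eps_k^+ ,
\]
and put $\theta=c_0/(8\varpi^2)$.

\section{The slow temperatures}\label{sec:slow}

In this section $\eps=\eps^-_K$ with $K$ large. Thus $v_K=N^{1/2}$, and $v_j\le N^{-1/2}$ for $j<K$. Put
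\[
 w_j=N^{1-j},\qquad \lambda=\frac{4\theta}\eps=\frac{c_0}{2\eps\varpi^2},\qquad \ell_0=L(2N)^K .
\]
For an interval $I$ of steps, define its \emph{gain} by
\[
 G_I=\Big|\sum_{n\in I\text{ regular}}o_{a_n}\Big|+C_1\sum_{n\in I\text{ bad}}(1+\xi_n).
\]
Here $C_1$ is large enough that, by Lemma~\ref{lem:step}(2), a bad step raises $\max(S_n,0)$ by at most $C_1(1+\xi_n)$.

\begin{proposition}\label{prop:gain}
The amplitude $\varpi$ can be chosen so that, for all large $K$, every interval $I$ of at most $\ell_0$ steps, every $g$ and every initial point,
\[
 \bb P\big(I\text{ contains no reset step, and }G_I+|I|(2N)^{-K}\ge g\big)\le e^{-\lambda(g-C)} .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: decomposition into cycles.} Suppose that $I$ contains no reset step. Let $f_j$ be the number of $n\in I$ with $\xi_n>\delta_j$. These steps split $I$ into at most $1+f_j$ intervals, which we call $j$-quiet.

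A \emph{piece of level $1$} is a $1$-quiet interval with its first step removed. It is a run by Lemma~\ref{lem:step}(1). For $j<K$, reduce every nonterminal piece of level $j$, and restrict the reduced run to each $(j+1)$-quiet interval. These restrictions are the \emph{pieces of level $j+1$}. By Lemma~\ref{lem:reduce}, the errors of a piece of level $j$ are at most $8^{j-1}C\delta_j\le\frac18$, so the recursion is legitimate. Each $j$-quiet interval contains at most one piece of level $j$.

Collect the $j$-cycles of all terminal pieces of level $j<K$, and the $K$-cycles of all pieces of level $K$. These cycles do not overlap. Let $n_j$ be the number of $j$-cycles collected.

Let $O_j$ be the sum of the absolute net outputs of the pieces of level $j$. A piece whose cycles are collected has at most two more forced slots than cycles. To every other piece we apply Lemma~\ref{lem:reduce}(2), noting that restriction removes at most $f_{j+1}$ slots in total. Therefore
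\[
 O_j\le n_j+2(1+f_j)+\frac{O_{j+1}+f_{j+1}}N\quad(j<K),\qquad O_K\le n_K+2(1+f_K).
\]
Next, a step lies in a collected cycle if it is more than $2^{K+3}$ steps away from the ends of $I$ and from all steps with $\xi_n>\delta_K$. Hence $|I|\le\sum_j2^jn_j+C2^K(1+f_K)$. Combining these bounds gives
\begin{equation}\label{eq:account}
 G_I+|I|(2N)^{-K}\le2\sum_{j\le K}w_jn_j+C+\Xi,
\end{equation}
where
\[
 \Xi=C\sum_{j\le K}w_jf_j+C\sum_{n\in I\text{ bad}}(1+\xi_n).
\]
The variable $\Xi$ depends only on $B$, and the constants do not depend on $\varpi$.

\emph{Step 2: the cost of one cycle.} Condition on $B$, and fix $j$ and $n$. We claim that, if a $j$-cycle starting at $n$ is collected, then an event occurs which is determined by time $t_{n+2^j}$ and whose conditional probability at time $t_n$ is at most
\begin{equation}\label{eq:onecycle}
 e^{-c_0/v_j}=e^{-2\lambda w_j}.
\end{equation}

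Let $j<K$. Both ends of the cycle are idle steps. Hence $|y(t_n)|\le2R$ and $|y(t_{n+2^j})|\ge1$, and the multipliers are as in Lemma~\ref{lem:sensor}. Apply \eqref{eq:sensor} from time $t_n$, with $\rho_0|y_0|\le\frac1{10}$. Whether or not $|y|$ reaches $R'$ in the meantime, $|Z|$ must reach $\frac25$ while $A\le c_2v_j$. The claim follows from \eqref{eq:cold}.

Let $j=K$, and consider only the part of the cycle after the move of disk $K$. Its multipliers are the same as in a terminal cycle, and $|y(t_i)|\le2R$ at each of its steps. Without noise, $|y|$ would stay below $R'/2$ between consecutive times $t_i$. So the probability that $|y|$ nevertheless reaches $R'$ is at most $2^Ke^{-c'/\eps}$ for some $c'>0$, which tends to zero. Otherwise, normalize $\mu$ to equal $\rho$ at the start of this part. As in \eqref{eq:sensor} and Lemma~\ref{lem:sensor}, we get $y(t_{n+2^K})=\mu(w+\beta(A))$ with $\mu\ge\frac12$, $A\ge c_1v_K$, and $w$ known at the start. By \eqref{eq:hot}, the total probability is at most $\frac12\le e^{-c_0/v_K}$.

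\emph{Step 3: summation.} Given $B$, the quiet intervals are known. The family of collected cycles is then specified by a first step and a number of cycles in each of at most $K(1+f_K)$ quiet intervals. Since $\log\ell_0\le CK$ for large $K$, there are at most $\exp(CK^2(1+f_K))$ possible families. For a fixed family, the bounds \eqref{eq:onecycle} multiply. By \eqref{eq:account}, the conditional probability of the event in the proposition is at most
\begin{equation}\label{eq:conditional}
 \exp\big(-\lambda(g-C)+CK^2\big)\,\exp\big(\lambda\Xi+CK^2f_K\big).
\end{equation}

The second factor is a product of independent factors, one for each step. A step with $\xi_n\le\delta_K$ contributes $1$. A step with $\delta_j<\xi_n\le\delta_{j-1}$, where $2\le j\le K$, contributes at most $\exp(C\lambda w_j+CK^2)$. By \eqref{eq:tail}, it has probability at most $Ce^{-\delta_j^2/(8\eps)}$. A bad step contributes at most $\exp(C\lambda(1+\xi_n)+CK^2)$, and $\bb P(\xi_n>u)\le Ce^{-c(1+u)/\eps}$ for $u\ge\delta_1$.

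Since $N\ge64$, we have $w_j\le C\delta_j^2$ for all $j$. We now fix $\varpi$ so large that the terms containing $\lambda$ are at most half of the corresponding tail exponents. The mean of each factor is then at most
\[
 1+CK\exp\big(CK^2-c\,\delta_K^2/\eps\big).
\]
Here $\delta_K^2/\eps\ge c(N/64)^K\ge c2^K$. The product of at most $\ell_0$ such means therefore tends to $1$. Since $K^2=o(\lambda)$, the proposition follows from \eqref{eq:conditional}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:family}(1)]
Let $\mc E=\{|s|\ge L\}$. Suppose first that the initial phase is an integer and that $|s|\le3$. Assume that $\mc E$ is first reached during step $n$, say at $s=L$. Let $n_0\le n$ be the last step with $S_{n_0}\le3$. Let $I$ consist of the steps $n_0,\dots,n-1$, together with step $n$ if it is bad. By Lemma~\ref{lem:step}(2), $I$ contains no reset step and $G_I\ge L-C$.

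If $|I|\le\ell_0$, apply Proposition~\ref{prop:gain} to $I$. Otherwise apply it to the first $\ell_0$ steps of $I$, with $g=L$. A union bound, in which $\ell_0=e^{o(\lambda)}$ is absorbed into the constant, gives
\begin{equation}\label{eq:slow}
 \bb P(\mc E\text{ is reached within the first }M\text{ steps})\le Me^{-\lambda(L-C)},\qquad M\ge1 .
\end{equation}
With probability tending to one, $M$ steps take time at least $M/2$. Taking $M=\lfloor\frac14e^{\lambda(L-C)}\rfloor$ gives the lower bound on $\bb E\tau_{\mc E}$. For $L\le C$ that bound is trivial after enlarging $C$. From a general point with $|s|\le1$, the phase reaches an integer before $|s|$ exceeds $3$, with probability tending to one.
\end{proof}

\section{The fast temperatures and the trap}\label{sec:fast}

If a set is reached within time $T$ with probability at least $p$ from every point, then its mean hitting time is at most $T/p$. We use this fact in both proofs below.

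\begin{proof}[Proof of Proposition~\ref{prop:family}(2)]
Let $\eps=\eps^+_k$. Let $(\bar x_n,\bar a_n)$ be the run of the tower with $k$ disks and zero digits.

\emph{Preparation.} The drift of $(\vph,x,y,z)$ is bounded independently of $L$ and $D$. By Girsanov's theorem, from any point, the following event has probability at least $e^{-C/\eps}$. Before time $2$, a step congruent to $1$ modulo $6$ begins, with
\[
 |x-\bar x_1|\le\eps^{1/3},\qquad |z|_\infty\le1,\qquad |y|\le\tfrac1{20}.
\]
Renumber this step as step $1$.

\emph{Counting.} Let $M=(2L+1)N^{k-1}2^k$, which is polynomial in $1/\eps$. By \eqref{eq:tail}, $\xi_n\le\eps^{1/3}$ for all $n\le M$ with probability tending to one. Condition on such a path $B$. Since $N\ge2^{10}$, we have $8^k\eps^{1/3}\to0$, and in particular $\eps^{1/3}\le\delta_k$.

Suppose that the instructions $\bar a_n$ have been executed so far. Consider a stack that currently holds $H\le k$ symbols. Its deviation from $\bar x_n$, multiplied by $4^H$, changes by at most $C4^k\eps^{1/3}$ per step. The only exceptions are the idle steps acting on that stack, which also halve it. By Lemma~\ref{lem:tower}, such a step occurs at least once in every $2^{k+1}$ steps. The deviation therefore stays below $C8^k\eps^{1/3}=o(1)$. All stacks of $\bar x_n$ are obtained from $0$ by pushes, so $x$ satisfies the core conditions for $\bar a_n$ with a fixed margin. By Lemma~\ref{lem:step}(3), the tower run continues as long as $y$ satisfies its core conditions.

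Apply \eqref{eq:sensor} and Lemma~\ref{lem:sensor} to each $k$-cycle, starting at the end of the first quarter of its idle step. For the first cycle, start at $T_1$ with $y(T_1)$ in place of $\rho_0y_0$. In either case this initial term has norm at most $\frac1{20}$. On the event in \eqref{eq:pass}, $|y|$ stays below $R'$, and
\[
 |y|\le2\Big(\tfrac1{20}+7\sqrt{c_2/c_1}\Big)\le R
\]
during all subsequent first quarters of the cycle. During the last of these quarters, also $|y|\ge\frac12(5-\frac1{20})\ge2$. So each cycle is completed with conditional probability at least $\frac12$.

There are at most $3LN^{k-1}$ cycles, and $N^{k-1}=v_*/(\eps\varpi^2)$. All $M$ steps thus follow the tower run with conditional probability at least
\[
 2^{-3LN^{k-1}}\ge\exp\Big(-\frac{c_0L}{8\eps\varpi^2}\Big)=e^{-\theta L/\eps}.
\]
Their net output is $2L+1$. By Lemma~\ref{lem:step}(3), $|s(T_n)|\ge L$ for some $n\le M+1$.

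\emph{Entering the trap.} Restart at the first such $T_n$. During the next quarter only $-U'$ acts on $s$, and it points away from $0$. With probability at least $e^{-C/\eps}$, the noise in $\vph$ stays small while the noise in $s$ moves it outward by $4$. Then $|s|$ reaches $L+4$.

Altogether, $\{|s|=L+4\}$ is reached in polynomial time with probability at least $e^{-(\theta L+C)/\eps}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:family}(3)]
On $\{|s|\ge L+3\}$, the score is a one-dimensional gradient diffusion in a well of depth $D$. This gives the lower bound.

For the upper bound, we give a path of bounded duration and action at most $D+C$ from any point to $\{|s|<1\}$. First steer $(x,z)$ to a point with $x\notin Q^4$ and $z=0$, letting the other coordinates follow the drift. This costs at most $C$, and $(x,z)$ then remains fixed at no cost. If $|s|>L+3$, move $s$ to $|s|=L+3$ along the reversed gradient flow, with short straight segments near its ends. This costs at most $D+1$. Wait until $\vph$ is an integer. During the first quarter move $s$ into $\{|s|\le L\}$, at cost at most $C$. The third quarter then brings $|s|$ below $1$ at no cost. The uniform large deviation lower bound completes the proof.
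\end{proof}

\section{A continuum of classes}\label{sec:mather}

\begin{proof}[Proof of Theorem~\ref{thm:mather}]
Let $r\in[0,L+1]$ have a finite expansion $r=S+\sum_j\msf d_jN^{-j}$, with $S$ an integer. Let $\gamma_r$ be the orbit of the drift started at $\vph=1$, $y=0$, $z=0$, $s=S$, with $x$ the infinite tower with digits $(\msf d_j)$. This orbit stays in the cores and executes the run of Lemma~\ref{lem:tower}. Along it $y=0$ and $s=S$. Choose an $\omega$-limit point $p_r$ of $\gamma_r$ with integer phase. Then $p_r\in\mc A$.

We claim that, if $r$ and $r'=r\pm N^{-k}$ are multiples of $N^{-k}$ in $[0,L+1]$ and $k\ge3$, then
\begin{equation}\label{eq:chain}
 V(p_r,p_{r'})\le C2^{-k}.
\end{equation}
Start at a point of $\gamma_r$ close to $p_r$, and follow the orbit until disk $k+1$ has just moved. Disk $k$ will land on it $2^{k-1}$ steps later. In between, only disks smaller than $k$ move. They may be placed on top of disk $k+1$, but none of them reads its label.

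During these steps, change the carry of that label from $0$ to $\pm1$. To do so, consider the peg with the smaller disks popped off, and move this point along a segment in $\frac23Q$, in equal increments. Apply one increment in the fourth quarter of each step. Each increment displaces $x$ by $O(2^{-k})$, so the total action is $O(2^{-k})$. The path stays in the cores.

Now follow the drift. Disk $k$ reads the carry, the counter adds $\pm N^{-k}$, and any overflow is added to $s$. Each carry entry is erased at the next move of its disk. After finitely many steps, $(\vph,x,y,s)$ therefore coincides with the corresponding part of $\gamma_{r'}$. From then on, $z$ converges exponentially to its value on $\gamma_{r'}$. The path thus comes arbitrarily close to $p_{r'}$. Since $V$ is continuous, \eqref{eq:chain} follows.

Consequently, for every $k$, the points $p_0$ and $p_{L+1}$ are joined in $\mc Q$ by a finite chain whose links have length at most $C2^{-k}$. In a compact metric space, this implies that they lie in the same connected component.

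It remains to show that they are distinct. Suppose $V(p_0,p_{L+1})=0$. For every $\eta>0$, the large deviation lower bound gives $T$ such that $\bb P^\eps_{p_0}(\tau_{\mc E}\le T)\ge e^{-\eta/\eps}$ for small $\eps$. For a large fixed $M$, the probability that $M$ steps take less than time $T$ is at most $e^{-2\eta/\eps}$. For small $\eta$ this contradicts \eqref{eq:slow} along $\eps_K^-$, because $L>C$ by our choice of $L$.
\end{proof}

\section{Large deviations when the classes have zero length}\label{sec:positive}

In this section $b$ is an arbitrary smooth drift. The last step of the proof adapts the disconnectedness argument of \cite{FFR}.

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Since $\mc X$ is compact, every sequence $\eps\to0$ has a subsequence along which $\pi_\eps$ satisfies a large deviation principle \cite[Lemma~4.1.23]{DZ}. It suffices to show that its rate function $W$ does not depend on the subsequence.

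For the stationary process, the pair $(X_0,X_T)$ satisfies the large deviation principle with rate $W(x)+V_T(x,y)$. Stationarity gives
\begin{equation}\label{eq:fixed}
 W(y)=\min_x\,[W(x)+V_T(x,y)],\qquad T>0 .
\end{equation}
In particular $W(y)\le W(x)+V(x,y)$, so $W$ is Lipschitz, and $\min W=0$.

\emph{Step 1: avoiding $\mc A$ is costly.} Let $G\supset\mc A$ be open and let $T>0$. Every orbit of $b$ visits $G$ at some multiple of $T$. By compactness, it does so at one of the times $T,\dots,n_0T$, with $n_0$ independent of the orbit. Paths that miss $G$ at all these times form a closed set, on which the action has a positive minimum. Thus the least action of a path missing $G$ at the times $T,\dots,nT$ tends to infinity with $n$.

The minimizing paths in \eqref{eq:fixed} have action at most $\max W$. Long minimizers therefore visit any prescribed neighborhood of $\mc A$, and we obtain
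\begin{equation}\label{eq:represent}
 W(y)=\min_{a\in\mc A}\,[W(a)+V(a,y)].
\end{equation}

\emph{Step 2: balance across a cut.} Let $\mc A$ be the disjoint union of nonempty compact sets $A$ and $A'$. Put
\[
 \Phi_W(A,A')=\min_{a\in A,\,a'\in A'}[W(a)+V(a,a')].
\]
We claim that $\Phi_W(A,A')=\Phi_W(A',A)$.

Take disjoint open neighborhoods $G$ of $A$ and $G'$ of $A'$, and fix $T>0$. Colour each time of the stationary chain $(X_{iT})_{i\in\bb Z}$ by the last of these two sets visited. By stationarity, the two possible changes of colour have the same probability. Hence, for every $n$,
\[
 \bb P(X_0\in G',X_T\in G)\le\sum_{i=1}^n\bb P(X_0\in G,X_{iT}\in G')+\bb P(X_{iT}\notin G\cup G'\text{ for }1\le i\le n).
\]
Take exponential rates and let $n\to\infty$, using Step 1. For $a\in A$ and $a'\in A'$ this gives
\[
 W(a')+V_T(a',a)\ge\min_{x\in\overline G,\,x'\in\overline{G'}}[W(x)+V(x,x')].
\]
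Shrink the neighborhoods, and minimize over $T$, $a$ and $a'$. We get $\Phi_W(A',A)\ge\Phi_W(A,A')$, and the claim follows by symmetry.

\emph{Step 3: uniqueness.} Let $W_1$ and $W_2$ be two subsequential rate functions, and put $f=W_1-W_2$. Then $|f(a)-f(a')|\le\mathfrak d(a,a')$ on $\mc A$. By hypothesis, the compact set $f(\mc A)$ therefore has Lebesgue measure zero.

If $f$ is not constant on $\mc A$, some number $u\notin f(\mc A)$ lies between two of its values. Put $A=\mc A\cap\{f<u\}$ and $A'=\mc A\cap\{f>u\}$. Then
\[
 \Phi_{W_1}(A,A')<\Phi_{W_2}(A,A')+u,\qquad \Phi_{W_1}(A',A)>\Phi_{W_2}(A',A)+u ,
\]
which contradicts Step 2. So $f$ is constant on $\mc A$, and hence on $\mc X$ by \eqref{eq:represent}. Since both minima vanish, $W_1=W_2$.

For the last assertion we use \cite[Theorem~1.1]{FFR}: for a smooth Tonelli Hamiltonian on a closed manifold of dimension at most three, the quotient Aubry set has zero one-dimensional Hausdorff measure. It applies to the Hamiltonian $b(x)\cdot p+|p|^2$.
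\end{proof}

\end{document}
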